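\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\cO{\mathcal{O}}
\newcommand\cE{\mathcal{E}}
\newcommand\cK{\mathcal{K}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\dcat{\mathrm{D}^b}
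\newcommand\hG{\widehat{G}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}

\title{Isogenies and derived equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Derived equivalent smooth complex projective varieties are known to have isogenous Picard varieties. Popa and Schnell conjectured that the Picard varieties are themselves derived equivalent. We disprove this, by showing that any two isogenous abelian varieties occur. The conjecture already fails in dimension three: for elliptic curves $E$ and $E'$ related by a cyclic isogeny of degree at most six, we find derived equivalent threefolds birational to $E\times\PP^2$ and $E'\times\PP^2$. We also determine which sets of elliptic curves without complex multiplication occur as Picard varieties within a single derived equivalence class. They are the subsets of Atkin--Lehner orbits.
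\end{abstract}
\maketitle

\section{Introduction}

An abelian variety and its dual are derived equivalent, so the derived category of a smooth projective variety $X$ need not determine the Picard variety $\Pic^0(X)$. It is known to determine the isogeny class of $\Pic^0(X)$. In this paper we prove that no finer relation holds in general between the Picard varieties of two derived equivalent varieties. Among three or more such varieties there are further constraints, and we find them all when the Picard variety is an elliptic curve without complex multiplication.

\subsection{Derived equivalences and Picard varieties}

By a theorem of R.~Rouquier \cite[Th\'eor\`eme~4.18]{Rou}, an equivalence $\dcat(X)\simeq\dcat(Y)$ induces an isomorphism of algebraic groups
\begin{equation}\label{eqn.rouquier}
\Aut^0(X)\times\Pic^0(X)\simeq\Aut^0(Y)\times\Pic^0(Y).
\end{equation}
This isomorphism may mix the two factors, as it does for the Fourier transform of S.~Mukai~\cite{Muk81}. M.~Popa and C.~Schnell~\cite{PS} nevertheless deduced from it that $\Pic^0(X)$ and $\Pic^0(Y)$ are isogenous. In particular the number of holomorphic $1$-forms is a derived invariant. For recent work on $2$-forms see R.~Abuaf~\cite{Abu}. Popa and Schnell proposed the following strengthening of their theorem.

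\begin{conjecture}[\cite{PS}]\label{conj.PS}
If $\dcat(X)\simeq\dcat(Y)$ then $\dcat(\Pic^0(X))\simeq\dcat(\Pic^0(Y))$.
\end{conjecture}

This is much stronger than isogeny. Indeed, by work of D.~Orlov~\cite{Orl} an abelian variety is derived equivalent to only finitely many others, and derived equivalent complex elliptic curves are isomorphic \cite[Corollary~5.46]{Huy}. The conjecture holds for curves, for abelian varieties, and when $\Aut^0(X)$ and $\Aut^0(Y)$ are affine. As reported in~\cite{PS}, it was verified for surfaces by T.~Pham.

\subsection{Dual fibrations}

Mukai extended the Fourier transform to abelian schemes in~\cite{Muk87}. Singular fibers were treated by T.~Bridgeland~\cite{Bri98} for elliptic surfaces, and by Bridgeland and A.~Maciocia~\cite{BM02} for threefolds. Passing to a dual fibration can change the topology of the total space: A.~Bak~\cite{Bak} and Schnell~\cite{Sch} used a fibration in abelian surfaces to show that the fundamental group is not a derived invariant.

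We dualize fibrations in which a constant abelian variety $A$ is glued to a varying family $U$ along a finite group $G$. Such a fibration contains $A$, whereas its largest constant quotient is $A/G$. Duality exchanges subobjects and quotients, and so changes the Albanese variety from $A/G$ to $A^\vee$. To allow singular fibers we isolate the property of the $G$-action on $U$ which is needed, see Definition~\ref{def.dual}. We verify it for elliptic surfaces by an equivariant version of the moduli construction in~\cite{Bri98}.

\subsection{Results}

Our main theorem is a converse to the theorem of Popa and Schnell. It disproves Conjecture~\ref{conj.PS}.

\begin{theorem}[Theorem~\ref{thm.main}]
Let $P$ and $Q$ be isogenous complex abelian varieties. Then there exist smooth projective varieties $X$ and $Y$ with
\[
\dcat(X)\simeq\dcat(Y),\qquad \Pic^0(X)\simeq P,\qquad \Pic^0(Y)\simeq Q.
\]
\end{theorem}

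For kernels of small exponent we may take $X$ and $Y$ stably birational to abelian varieties.

\begin{theorem}[Theorem~\ref{thm.birational}]\label{thm.birational_intro}
Let $A$ be an abelian variety, and $G\subset A$ a product of $r$ cyclic groups of order at most $6$. Then there exist derived equivalent smooth projective varieties which are birational, respectively, to
\[
(A/G)\times\PP^{2r}\qquad\text{and}\qquad A^\vee\times\PP^{2r}.
\]
\end{theorem}

This applies to every $G$ killed by $60$. In particular it gives counterexamples in the least possible dimension.

\begin{corollary}[Corollary~\ref{cor.threefolds}]
Conjecture~\ref{conj.PS} fails for uniruled threefolds, for threefolds with trivial canonical bundle, and for threefolds of Kodaira dimension one.
\end{corollary}

\begin{remark}
The bound in Theorem~\ref{thm.birational_intro} comes from the torsion on rational elliptic surfaces. We do not know whether arbitrary isogenous abelian varieties are stably birational to derived equivalent varieties.
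\end{remark}

Finally we consider a whole derived equivalence class. Given an elliptic curve $E$ and a cyclic subgroup $G$ of order $n$, write $G_d\subset G$ for the subgroup of order $d$. The associated \emph{Atkin--Lehner orbit} is the set of isomorphism classes
\begin{equation}\label{eqn.AL}
\big\{\,E/G_d \;\big|\; d\text{ divides }n,\ \gcd(d,n/d)=1\,\big\}.
\end{equation}

\begin{theorem}[Theorem~\ref{thm.AL}]
A set of isomorphism classes of elliptic curves without complex multiplication consists of Picard varieties of pairwise derived equivalent smooth projective varieties if and only if it is contained in an Atkin--Lehner orbit.
\end{theorem}

\subsection*{Notation}
We work over $\CC$. Varieties are smooth, connected and projective unless stated otherwise, and $\dcat$ stands for the bounded coherent derived category. We write $A^\vee$ for the dual of an abelian variety or abelian scheme~$A$, and $b_1$ for the first Betti number. The group $G$ is always finite abelian, with character group~$\hG$. For a $G$-equivariant sheaf $\cE$ and $\chi\in\hG$, the sheaf $\cE\otimes\chi$ is $\cE$ with its linearization multiplied by $\chi$.

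\section{Dual group actions}

We define duals of actions of $G$, and construct them in two settings.

\subsection{Duals}

\begin{definition}\label{def.dual}
Let $G$ act on a variety $U$. A \emph{dual} of $U$ is a variety $U'$ of the same dimension with an action of $\hG$, together with a coherent sheaf $\cK$ on $U\times U'$ which is flat over $U'$. The sheaf $\cK$ carries a linearization for $G$ acting on the first factor, and a linearization for $\hG$ acting on the second. Writing $\cK_u$ for the $G$-equivariant sheaf on $U$ given by a point $u\in U'$, we require the following.
\begin{itemize}
\item[$(H)$] For each $\chi\in\hG$, the isomorphism given by the $\hG$-linearization is $G$-equivariant as a map
\[
\cK\otimes\chi\xrightarrow{\ \sim\ }(1\times\chi)^*\cK.
\]
\item[$(O)$] We have $\Hom(\cK_u,\cK_u)^G=\CC$, and $\Ext^\bullet(\cK_u,\cK_v)^G=0$ for $u\neq v$.
\item[$(S)$] There are $G$-equivariant isomorphisms $\cK_u\otimes\omega_U\simeq\cK_u$.
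\end{itemize}
\end{definition}

Condition $(H)$ says that the two linearizations combine to an action of the Heisenberg group of $G$.

\begin{remark}\label{rem.products}
Suppose that $U_i'$ is a dual for an action of $G_i$ on $U_i$, where $i=1,2$. By the K\"unneth formula $U_1'\times U_2'$, with the sheaf $\cK_1\boxtimes\cK_2$, is a dual for the action of $G_1\times G_2$ on $U_1\times U_2$.
\end{remark}

\subsection{Abelian schemes}

In characteristic zero, distinct torsion sections of an abelian scheme over a connected base are disjoint. A finite group of sections therefore acts freely by translation.

\begin{proposition}\label{prop.abelian}
Let $U\to B$ be a projective abelian scheme over a variety $B$, and let $G$ be a finite group of sections. Then $U'=(U/G)^\vee$ is a dual of $U$. The group $\hG$ acts on it freely by translations, and $U'/\hG\simeq U^\vee$.
\end{proposition}

\begin{proof}
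Identify $G$-equivariant sheaves on $U$ with sheaves on $U/G$. The line bundles $\cO_U\otimes\chi$ then give sections of $U'$, which make up the kernel of the dual isogeny $U'\to U^\vee$. This defines the action of $\hG$ and identifies its quotient.

Let $\cK$ be the pullback to $U\times_BU'$ of the Poincar\'e bundle, trivialized along the zero section of $U$. We view it as a $G$-equivariant sheaf on $U\times U'$. By the universal property there is a unique equivariant isomorphism $\cK\otimes\chi\to(1\times\chi)^*\cK$ respecting the trivializations. By uniqueness these isomorphisms satisfy the cocycle condition, so they form a $\hG$-linearization satisfying $(H)$.

The sheaves $\cK_u$ correspond to algebraically trivial line bundles on fibers of $U/G\to B$, and so are simple. If two of them lie on different fibers then their supports are disjoint. If they are line bundles $L\not\simeq M$ on the same fiber then, as the normal bundle of the fiber is trivial, their local Ext sheaves are sums of copies of $L^{-1}\otimes M$. This bundle has no cohomology, and $(O)$ follows. Lastly $\omega_{U/G}$ is trivial on each fiber, which gives $(S)$.
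\end{proof}

We will need such families with no holomorphic $1$-forms. We get them by the classical method of slicing the Satake compactification.

\begin{lemma}\label{lem.siegel}
Every finite abelian group $G$ acts on a variety $U$ having a dual $U'$ such that $b_1(U)=b_1(U')=0$.
\end{lemma}

\begin{proof}
Choose $N\geq3$ and $g\geq3$ with $G\subset(\ZZ/N)^{2g}$. Let $\mathcal{A}$ be the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. It is smooth and quasi-projective, and carries a universal family. Its fundamental group is the principal congruence subgroup $\Gamma\subset\mathrm{Sp}_{2g}(\ZZ)$ of level $N$.

The Satake compactification of $\mathcal{A}$ is projective, with boundary of codimension $g\geq3$. A general linear section $B$ of dimension two therefore lies in $\mathcal{A}$, and is a smooth projective surface. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part~II, Section~5.1]{GM}, it is connected and $\pi_1(B)\to\Gamma$ is an isomorphism.

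Let $f\colon U\to B$ be the universal family. The level structure makes $G$ a group of sections, and we take $U'$ from Proposition~\ref{prop.abelian}. The group $\Gamma$ has Kazhdan's property~(T), hence finite abelianization \cite[Chapter~1]{BHV}, so $H^1(B,\QQ)=0$. Furthermore
\[
H^0(B,R^1f_*\QQ)=(\QQ^{2g})^\Gamma=0.
\]
The Leray spectral sequence gives $b_1(U)=0$. The same argument applies to $U'$, which is isogenous to $U$ over $B$.
\end{proof}

\subsection{Elliptic surfaces}

Let $\pi\colon S\to C$ be a relatively minimal elliptic surface with zero section $\Sigma$, and let $G$ be a group of $n$ torsion sections. Translation extends to an action of $G$ on $S$. This action is free on the union $S^\circ$ of the smooth fibers, but may have fixed points on the other fibers.

We use moduli of equivariant sheaves. Fix an ample divisor $H$ pulled back from the singular surface $S/G$. The slope of a one-dimensional sheaf $\cE$ is its Euler characteristic divided by $H\cdot c_1(\cE)$. For pure equivariant sheaves, stability and semistability are tested on invariant subsheaves. Such sheaves are modules over a coherent sheaf of algebras on $S/G$, so by \cite[Theorem~4.7]{Sim} the semistable ones with given Hilbert polynomial have a quasi-projective moduli scheme. Over the stable locus the moduli stack is a $\mathbb{G}_m$-gerbe, and the tangent space at $\cE$ is $\Ext^1(\cE,\cE)^G$. The moduli scheme is projective: maximal destabilizing subsheaves are invariant, so Langton's semistable reduction \cite[Theorem~2.B.1]{HL} applies equivariantly. See also~\cite{Nir}.

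\begin{proposition}\label{prop.elliptic}
The surface $S$ has a dual $S'$. It is equivariantly birational to $S^\circ/G$, on which $\hG$ acts faithfully by translation by torsion sections.
\end{proposition}

\begin{proof}
Write $F$ for the numerical class of a fiber.

\smallskip
\emph{Choice of polarization.} There are finitely many $G$-invariant divisors $D$ with $0<D<\pi^*c$ for some $c\in C$. None is numerically proportional to $F$, since $D\equiv tF$ would give $0<t<1$ and $t=D\cdot\Sigma\in\ZZ$. The invariant classes $nD-jF$ for $0\leq j\leq n$ are therefore nonzero. The intersection form is nondegenerate on the invariant part of $\mathrm{NS}(S)_\QQ$, so we may choose $H$ orthogonal to none of them. As $0<H\cdot D<H\cdot F$, this means that
\begin{equation}\label{eqn.generic}
n\,\frac{H\cdot D}{H\cdot F}\notin\ZZ
\end{equation}
for all such $D$. Let $M$ be the moduli scheme of semistable equivariant sheaves with Hilbert polynomial $m\mapsto(H\cdot F)m+n$.

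\smallskip
\emph{The surface $S'$.} A point of $S^\circ/G$ is an orbit $Z$ in a smooth fiber $S_c$. It gives a stable equivariant sheaf $\cO_{S_c}(Z)$ of Euler characteristic $n$. These sheaves are precisely the pullbacks of the line bundles of degree one on the curves $S_c/G$, so we obtain an injective morphism $S^\circ/G\to M$. Let $S'$ be the closure of its image, with the reduced structure. It is an integral projective surface birational to $S^\circ/G$.

Every point of $S'$ is represented by a flat limit $\cE$ of such sheaves, so the fundamental cycle of $\cE$ is a fiber $\pi^*c$. A nonzero proper saturated invariant subsheaf of $\cE$ has fundamental cycle $D$ as above. By~\eqref{eqn.generic} its slope cannot equal $n/(H\cdot F)$. Hence every point of $S'$ is stable.

Tensoring with $\chi\in\hG$ preserves stability and Hilbert polynomials. It also preserves the degree one line bundles on $S_c/G$, where it acts as translation by the torsion point $\cO_{S_c}\otimes\chi$ of $\Pic^0(S_c/G)$. This point is nonzero for $\chi\neq1$. So $\hG$ acts on $S'$ in the manner claimed.

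\smallskip
\emph{The universal sheaf.} For a sheaf $\cE$ in $S'$ consider the line
\[
\delta(\cE)=\det R\Gamma\big(S,\cE\otimes^{\mathbf{L}}\cO_\Sigma\big).
\]
Scalar automorphisms of $\cE$ act on it with weight $F\cdot\Sigma=1$. It follows that $S'$ is a fine moduli space for its equivariant sheaves equipped with a trivialization of $\delta$, and that such pairs have no nontrivial automorphisms. Let $\cK$ be the universal sheaf. As $\delta$ does not involve the linearization, there is a unique equivariant isomorphism $\cK\otimes\chi\to(1\times\chi)^*\cK$ respecting the trivializations. By uniqueness these form a $\hG$-linearization, and $(H)$ holds.

\smallskip
\emph{Conditions $(S)$ and $(O)$.} As $\pi$ is relatively minimal and has a section, the natural map $\pi^*\pi_*\omega_S\to\omega_S$ is an isomorphism. Translations preserve the holomorphic $1$-form on an elliptic curve, so $G$ acts trivially on $\pi_*\omega_S$. Thus $\omega_S$ is equivariantly trivial near each fiber, which proves $(S)$. Serre duality now gives
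\[
\Ext^2(\cK_u,\cK_v)^G\simeq\big(\Hom(\cK_v,\cK_u)^G\big)^*.
\]
By stability, the invariant parts of $\Hom$ and $\Ext^2$ have dimension one if $u=v$, and vanish otherwise. The number
\[
\sum_i(-1)^i\dim\Ext^i(\cK_u,\cK_v)^G
\]
is constant on $S'\times S'$. It vanishes when the two supports are disjoint, hence always. Therefore $\Ext^1(\cK_u,\cK_v)^G$ is zero for $u\neq v$, proving $(O)$, and has dimension two for $u=v$. The latter shows that $S'$ is smooth.
\end{proof}

\section{Derived equivalences and Picard varieties}

We glue a pair of duals to an abelian variety, and then read off the Picard varieties.

\subsection{The equivalence}

We use the criterion of A.~Bondal, Orlov and Bridgeland in the following form.

\begin{proposition}[{\cite[Theorem~1.1]{Bri99}}]\label{prop.criterion}
Let $X$ and $Y$ be varieties of the same dimension, and $\cQ$ a coherent sheaf on $X\times Y$ which is flat over $Y$. Suppose that for all points $y\neq z$ of $Y$ we have
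\begin{equation}\label{eqn.criterion}
\Hom(\cQ_y,\cQ_y)=\CC,\qquad \Ext^\bullet(\cQ_y,\cQ_z)=0,\qquad \cQ_y\otimes\omega_X\simeq\cQ_y.
\end{equation}
Then the Fourier--Mukai functor $\dcat(Y)\to\dcat(X)$ with kernel $\cQ$ is an equivalence.
\end{proposition}

Let $G$ be a finite subgroup of an abelian variety $A$. By Proposition~\ref{prop.abelian}, with $B$ a point, $A'=(A/G)^\vee$ is a dual of $A$. We write $\cP$ for the corresponding line bundle on $A\times A'$, and regard $\hG$ as a subgroup of $A'$. Let $G$ also act on a variety $U$ with dual $(U',\cK)$. Put
\begin{equation}\label{eqn.XY}
X=(A\times U)/G,\qquad Y=(A'\times U')/\hG,
\end{equation}
where the actions are
\[
g\cdot(a,u)=(a+g,\,gu),\qquad \chi\cdot(a,u)=(a-\chi,\,\chi u).
\]
Both actions are free, so $X$ and $Y$ are smooth projective varieties of the same dimension.

\begin{proposition}\label{prop.equivalence}
The sheaf $\cP\boxtimes\cK$ descends to a sheaf $\cQ$ on $X\times Y$ satisfying~\eqref{eqn.criterion}. In particular $\dcat(X)\simeq\dcat(Y)$.
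\end{proposition}

\begin{proof}
The sheaf $\cP\boxtimes\cK$ is linearized for $G$ and for $\hG$. By $(H)$, an element $\chi$ twists the $G$-linearization of $\cP$ by $\chi^{-1}$, and that of $\cK$ by $\chi$. These twists cancel, so the two linearizations of $\cP\boxtimes\cK$ commute. As $G\times\hG$ acts freely, the sheaf descends to a sheaf $\cQ$ on $X\times Y$, which is flat over $Y$.

Let $y$ and $z$ be represented by $(a,u)$ and $(b,v)$ in $A'\times U'$. Then $\cQ_y$ corresponds to the equivariant sheaf $\cP_a\boxtimes\cK_u$, and
\[
\Ext^\bullet_X(\cQ_y,\cQ_z)\simeq\big(\Ext^\bullet_A(\cP_a,\cP_b)\otimes\Ext^\bullet_U(\cK_u,\cK_v)\big)^G.
\]
If $b-a\notin\hG$ then $\cP_a$ and $\cP_b$ are distinct points of $A^\vee$, and the first factor vanishes. Otherwise we may change the representative of $z$ so that $b=a$. The first factor is then $H^\bullet(A,\cO_A)$, on which translations act trivially, so that
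\[
\Ext^\bullet_X(\cQ_y,\cQ_z)\simeq H^\bullet(A,\cO_A)\otimes\Ext^\bullet_U(\cK_u,\cK_v)^G.
\]
Here $y=z$ if and only if $u=v$. The first two conditions in~\eqref{eqn.criterion} thus follow from $(O)$. The third follows from $(S)$, because $\omega_A$ is equivariantly trivial.
\end{proof}

\begin{remark}
When $U$ and $U'$ are as in Proposition~\ref{prop.abelian}, the varieties $X$ and $Y$ are dual abelian schemes over $B$, and the equivalence is that of Mukai~\cite{Muk87}.
\end{remark}

\subsection{Picard varieties}

\begin{lemma}\label{lem.albanese}
Let $f\colon X\to T$ be a smooth morphism from a variety onto an abelian variety. Suppose that its fibers are connected and have $b_1=0$. Then $\Alb(X)\simeq T$ and $\Pic^0(X)\simeq T^\vee$.
\end{lemma}

\begin{proof}
The morphism $f$ is a topological fiber bundle. For a fiber $F$ we have an exact sequence
\[
H_1(F,\ZZ)\to H_1(X,\ZZ)\to H_1(T,\ZZ)\to0
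\]
whose first term is finite. Hence $\Alb(X)\to T$ induces an isomorphism on integral first homology, and so is an isomorphism.
\end{proof}

\begin{proposition}\label{prop.picard}
If $b_1(U)=b_1(U')=0$ then the varieties~\eqref{eqn.XY} satisfy
\[
\Pic^0(X)\simeq(A/G)^\vee,\qquad \Pic^0(Y)\simeq A.
\]
\end{proposition}

\begin{proof}
The projections
\begin{equation}\label{eqn.projections}
X\to A/G,\qquad Y\to A'/\hG\simeq A^\vee
\end{equation}
are \'etale locally trivial, with fibers $U$ and $U'$ respectively. We apply Lemma~\ref{lem.albanese} to each.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm.main}
Let $P$ and $Q$ be isogenous abelian varieties. Then there exist derived equivalent varieties $X$ and $Y$ with $\Pic^0(X)\simeq P$ and $\Pic^0(Y)\simeq Q$.
\end{theorem}

\begin{proof}
Put $A=Q$. As $P$ is isogenous to $P^\vee$, there is an isogeny $A\to P^\vee$. Let $G$ be its kernel, and take $U$ and $U'$ from Lemma~\ref{lem.siegel}. The varieties~\eqref{eqn.XY} are as required by Propositions~\ref{prop.equivalence} and~\ref{prop.picard}.
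\end{proof}

\subsection{Birational models}

To describe $X$ and $Y$ birationally we use a theorem of J.~Blanc~\cite{Bla}. It states that a finite cyclic group acting faithfully on a rational surface is birationally conjugate to a subgroup of $\Aut(\PP^2)$, provided that no nontrivial element fixes pointwise a curve of positive geometric genus. Such a subgroup is diagonalizable, so the action is then birational to a linear action on $\CC^2$.

\begin{theorem}\label{thm.birational}
Let $G\subset A$ be a product of $r$ cyclic groups of order at most $6$. Then there exist derived equivalent varieties $X$ and $Y$ which are birational to $(A/G)\times\PP^{2r}$ and $A^\vee\times\PP^{2r}$ respectively.
\end{theorem}

\begin{proof}
Write $G=G_1\times\dots\times G_r$. Rational elliptic surfaces with a section of order $n$ exist for every $n\leq6$, for instance among those of A.~Beauville~\cite{Bea}. So each $G_i$ acts by translations on a rational elliptic surface $S_i$. Let $S_i'$ be the dual given by Proposition~\ref{prop.elliptic}. It is dominated by $S_i$, hence is rational.

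On a relatively minimal elliptic surface, translation by a nonzero torsion section acts freely on the smooth fibers, and every component of a singular fiber is rational. So it fixes no curve of positive genus. Blanc's theorem thus applies to the action of $G_i$ on $S_i$. It also applies to the action of $\hG_i$ on the relatively minimal model of $S_i^\circ/G_i$, which is equivariantly birational to $S_i'$.

By Remark~\ref{rem.products} we may form the varieties~\eqref{eqn.XY} with $U=\prod S_i$ and $U'=\prod S_i'$. They are derived equivalent by Proposition~\ref{prop.equivalence}. By the above, $X$ is birational to $(A\times V)/G$ for a representation $V$ of dimension $2r$. This is a vector bundle over $A/G$, so it is birational to $(A/G)\times\PP^{2r}$. In the same way $Y$ is birational to a vector bundle of rank $2r$ over $A'/\hG\simeq A^\vee$.
\end{proof}

\begin{corollary}\label{cor.threefolds}
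Let $E$ and $E'$ be elliptic curves related by a cyclic isogeny of degree $n\leq6$. Then $E\times\PP^2$ and $E'\times\PP^2$ are birational to derived equivalent threefolds. If $n=2$ then $E$ and $E'$ are also the Picard varieties of derived equivalent threefolds with trivial canonical bundle, and of derived equivalent threefolds of Kodaira dimension one. Whenever $E\not\simeq E'$, each of these pairs violates Conjecture~\ref{conj.PS}.
\end{corollary}

\begin{proof}
Take $A=E$, with $G$ the kernel of the isogeny. As elliptic curves are self-dual, the first claim is the case $r=1$ of Theorem~\ref{thm.birational}.

For $n=2$, let $S\to\PP^1$ be the relatively minimal model of
\[
y^2=x(x^2+\alpha x+\beta)
\]
for general binary forms $\alpha$ and $\beta$ of degrees $2k$ and $4k$, with $G$ generated by the section $(0,0)$. Then $b_1(S)=0$ and $\omega_S\simeq\pi^*\cO(k-2)$. The dual $S'$ is dominated by $S$, so $b_1(S')=0$ too. By Propositions~\ref{prop.equivalence} and~\ref{prop.picard}, the threefolds~\eqref{eqn.XY} are derived equivalent and have Picard varieties $E'$ and $E$. Now $\omega_X$ is the pullback of $\cO(k-2)$ from $\PP^1$. It is trivial for $k=2$, and $X$ has Kodaira dimension one for $k\geq3$. Both properties pass to $Y$ by \cite[Propositions~4.1 and~6.1]{Huy}.

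The last claim holds because derived equivalent complex elliptic curves are isomorphic \cite[Corollary~5.46]{Huy}.
\end{proof}

\begin{example}
The curves
\[
y^2=x(x^2+x+1)\qquad\text{and}\qquad y^2=x(x^2-2x-3)
\]
are related by an isogeny of degree two. They are not isomorphic, having $j$-invariants $2048/3$ and $35152/9$.
\end{example}

\section{Atkin--Lehner orbits}

To obtain more than two Picard varieties, we dualize only a part of the group $G$. The following makes the equivalence compatible with the remaining part.

\begin{lemma}\label{lem.twist}
In~\eqref{eqn.XY}, suppose that $A$ is an elliptic curve and that $G$ has order $d$. Let $T\subset A$ be a cyclic subgroup of order $e$ coprime to $d$. Identify $A'$ with $A/G$ by the principal polarization, and let $T$ act on $X$ and $Y$ by translation on $A$ and $A'$. Then there is a $Y$-flat sheaf $\cQ'$ on $X\times Y$ which satisfies~\eqref{eqn.criterion} and is equivariant for the diagonal action of~$T$.
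\end{lemma}

\begin{proof}
Choose an integer $m$ with $dm\equiv1$ modulo $e$. Take the line bundle $\cO([0])$ on $A/G$, and a line bundle of degree $m$ on $A'/\hG$. Let $\cQ'$ be the tensor product of $\cQ$ with their pullbacks along~\eqref{eqn.projections}. It still satisfies~\eqref{eqn.criterion}. It is the descent of $\cP'\boxtimes\cK$, where $\cP'$ is the corresponding twist of $\cP$.

Under our identification, the Poincar\'e bundle on $A'\times A'$ is given by the divisor
\[
\Delta-\{0\}\times A'-A'\times\{0\},
\]
with $\Delta$ the diagonal. So $\cP'$ is the pullback to $A\times A'$ of
\[
\cO(\Delta)\otimes p_2^*N
\]
for a line bundle $N$ on $A'$ of degree $dm-1$. The isomorphism class of $\cO(\Delta)$ is invariant under diagonal translations. That of $N$ is invariant under translation by $e$-torsion points, since $e$ divides its degree. Hence the isomorphism class of $\cP'$ is invariant under the diagonal action of $T$. As $T$ is cyclic, we may choose a $T$-linearization of $\cP'$.

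The linearizations for $G$, $\hG$ and $T$ all take values in the theta group of $\cP'$, that is, the group of automorphisms of $\cP'$ covering translations of $A\times A'$. Commutators in this group are scalars, and depend bimultiplicatively on the underlying translations. Since $d$ and $e$ are coprime, the linearization for $T$ commutes with those for $G$ and $\hG$. Letting $T$ act trivially on $U$, $U'$ and $\cK$, it therefore descends to~$\cQ'$.
\end{proof}

We also need a standard descent statement. It is a special case of results of Bridgeland and Maciocia~\cite{BM17} and D.~Ploog~\cite{Plo}, and we include the short proof.

\begin{lemma}\label{lem.descent}
Let a finite group $T$ act freely on varieties $X$ and $Y$ of the same dimension. Suppose that there is a $Y$-flat sheaf $\cQ'$ on $X\times Y$ which satisfies~\eqref{eqn.criterion} and is diagonally equivariant. Then for any variety $W$ with an action of $T$ we have
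\[
\dcat\big((X\times W)/T\big)\simeq\dcat\big((Y\times W)/T\big).
\]
\end{lemma}

\begin{proof}
The sheaf $\cR=\cQ'\boxtimes\cO_{\Delta_W}$ on $(X\times W)\times(Y\times W)$ is diagonally equivariant, is flat over $Y\times W$, and satisfies~\eqref{eqn.criterion}. Write $\rho$ for the quotient map of $X\times W$. Then $(\rho\times1)_*\cR$ is equivariant for the action on $Y\times W$, so descends to a flat family over $(Y\times W)/T$. Its member at the orbit of a point $w$ is $\rho_*\cR_w$. By adjunction and equivariance,
\[
\Ext^\bullet(\rho_*\cR_w,\rho_*\cR_{w'})\simeq\bigoplus_{t\in T}\Ext^\bullet(\cR_{tw},\cR_{w'}).
\]
As $T$ acts freely, the first two conditions in~\eqref{eqn.criterion} follow. The third follows from the projection formula, because $\rho$ is \'etale. We conclude by Proposition~\ref{prop.criterion}.
\end{proof}

\begin{theorem}\label{thm.AL}
Let $\mathcal{S}$ be a nonempty set of isomorphism classes of elliptic curves without complex multiplication. The following are equivalent.
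\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a variety $X$ such that every member of $\mathcal{S}$ is the Picard variety of a variety derived equivalent to $X$.
\item The set $\mathcal{S}$ is contained in an Atkin--Lehner orbit~\eqref{eqn.AL}.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Realizing an orbit.} Let $E$ be an elliptic curve, and $G\subset E$ a cyclic subgroup of order $n$. For each prime $p$ dividing $n$, apply Lemma~\ref{lem.siegel} to the $p$-primary part of $G$ to get a variety $U_{(p)}$ and a dual. Put
\[
X=\Big(E\times\prod_p U_{(p)}\Big)\Big/G.
\]
Take a factorization $n=de$ with $d$ and $e$ coprime. It suffices to find a variety with Picard variety $E/G_e$ which is derived equivalent to $X$.

Write $U_d$ and $U_e$ for the products of the $U_{(p)}$ over the primes dividing $d$ and $e$ respectively. By Remark~\ref{rem.products} the action of $G_d$ on $U_d$ has a dual $U_d'$, with $b_1(U_d')=0$. Set $E'=E/G_d$, and form the varieties~\eqref{eqn.XY}, namely
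\[
X_0=(E\times U_d)/G_d,\qquad Y_0=(E'\times U_d')/\hG_d.
\]
Here $\hG_d$ is the kernel of the dual isogeny $E'\to E$, so it equals $E[d]/G_d$. Since $G_e\cap E[d]=0$, the group $G_e$ acts freely on $E/G_d$ and on $E'/\hG_d=E/E[d]$. It therefore acts freely on $X_0$ and $Y_0$. By Lemmas~\ref{lem.twist} and~\ref{lem.descent}, the variety $X=(X_0\times U_e)/G_e$ is derived equivalent to
\[
Y=(Y_0\times U_e)/G_e.
\]
Now $Y$ is an \'etale locally trivial bundle with fiber $U_d'\times U_e$ over
\[
E/(E[d]+G_e)\simeq E/G_e,
\]
where the isomorphism is induced by multiplication by $d$. Thus $\Pic^0(Y)\simeq E/G_e$ by Lemma~\ref{lem.albanese}.

\smallskip
\emph{The converse.} Assume (i). We may suppose that $E=\Pic^0(X)$ belongs to $\mathcal{S}$. Let $E'$ be the largest quotient of $\Aut^0(X)$ which is an abelian variety, and put $R=E\times E'$. Passing to largest abelian variety quotients in~\eqref{eqn.rouquier} shows that every member of $\mathcal{S}$ is a direct factor of $R$.

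By the theorem of Nishi and Matsumura~\cite{Mat}, see also~\cite{PS}, the natural homomorphism $E'\to\Alb(X)$ has finite kernel. If $E'=0$ then $\mathcal{S}=\{E\}$, and we are done. Otherwise $E'$ is isogenous to $E$. Taking an isogeny of least degree, we have $E'\simeq E/G$ with $G$ cyclic of some order $n$. Choose periods so that
\[
E=\CC/(\ZZ\omega_1+\ZZ\omega_2)
\]
and $G$ is generated by $\omega_1/n$. Then
\[
R\simeq\CC^2/(\omega_1M_1\oplus\omega_2M_2),\qquad M_1=\ZZ\oplus\tfrac1n\ZZ,\qquad M_2=\ZZ\oplus\ZZ.
\]
As $E$ has no complex multiplication, the endomorphisms of $R$ are the rational $2\times2$ matrices preserving both $M_1$ and $M_2$. A one-dimensional direct factor of $R$ is the image of such a matrix $\epsilon$ which is idempotent of rank one. Then $\epsilon M_1/\epsilon M_2$ is a direct summand of $M_1/M_2\simeq\ZZ/n$, so its order $d$ divides $n$ and is coprime to $n/d$. Writing $\epsilon M_2=\ZZ v$, we have $\epsilon M_1=\frac1d\ZZ v$. The factor is therefore
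\[
\CC/\big(\tfrac1d\ZZ\omega_1+\ZZ\omega_2\big)=E/G_d,
\]
which lies in the orbit~\eqref{eqn.AL}.
\end{proof}

\begin{remark}
Let $E$ have no complex multiplication. Then the curves $E/G_d$ in~\eqref{eqn.AL} are pairwise non-isomorphic. So if $n$ has $r$ distinct prime factors, we obtain $2^r$ pairwise derived equivalent varieties, no two of whose Picard varieties are derived equivalent. On the other hand, a member of an orbit admits an isogeny of degree two to at most one other member. Hence $E$ and two of its quotients by distinct subgroups of order two never occur in a single derived equivalence class, although any two of these three curves do.
\end{remark}

\end{document}
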